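\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\qed}{\hspace*{\fill}\rule{3mm}{3mm}}
\newcommand{\Pf}{\noindent{\em Proof.} }
\newcommand{\Rk}{\noindent{\em Remark} }
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\title{Euclidean Distortion via Heat Flow\footnote{2020 {\em Mathematics Subject Classification}. Primary 46B85; Secondary 30L05, 53C23.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an $n$-point metric space with Markov type 2 constant $M$ embeds into Hilbert space with distortion $O(M\sqrt{\log n})$, which is sharp. For Markov type $p<2$, the expected bound $(\log n)^{1/p}$ holds for subsets of $p$-smooth Banach spaces but fails for general metric spaces. This settles a question of Andoni, Naor and Neiman for every $p$. The method also yields a Lipschitz extension theorem.
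\end{abstract}

\section{Introduction}

A basic aim of metric geometry is to tell from intrinsic quantities how far a space is from being Euclidean. For normed spaces this is achieved by the theory of type and cotype. For metric spaces the starting point is Bourgain's theorem \cite{bo} that any $n$ points embed into Hilbert space with distortion $O(\log n)$. Expander graphs show that nothing better holds in general \cite{llr}, so an improvement must come from a condition which excludes them.

One feature of an expander is that its random walk runs away at linear speed. In Hilbert space a stationary reversible walk is at most diffusive. Ball's Markov type \cite{ba} measures this difference, and it has been estimated for many spaces. It is a standard source of lower bounds for distortion. Our theme is the opposite direction, namely to construct embeddings knowing only that walks are slow.
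\\

\noindent{\bf Definition}. The {\em Euclidean distortion} $c_2(X)$ of a metric space $(X,d)$ is the infimum of the $D$ for which some map $f$ into Hilbert space satisfies $d(x,y)/D\le\|f(x)-f(y)\|\le d(x,y)$. The {\em Markov type $p$ constant} $M_p(X)$ is the infimum of the $M\ge1$ such that
\[
\E\, d(f(Z_0),f(Z_t))^p\le M^p\,t\;\E\, d(f(Z_0),f(Z_1))^p ,\qquad t=1,2,\dots,
\]
for every stationary reversible Markov chain $Z$ on a finite set and every map $f$ of that set into $X$.
\\

\Rk 1. Andoni, Naor and Neiman \cite{ann} asked whether, for $1<p\le2$, a bound on $M_p(X)$ forces $c_2(X)=O((\log n)^{1/p})$ for $n$-point spaces $X$.

\Rk 2. A Banach space is {\em $p$-smooth with constant} $K\ge1$ if
\begin{equation}\label{smooth}
\tfrac12\left(\|x+y\|^p+\|x-y\|^p\right)\le\|x\|^p+K^p\|y\|^p .
\end{equation}
Such spaces have Markov type $p$ \cite{npss}. Every superreflexive space is $p$-smooth for some $p>1$ after renorming \cite{pi}.
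\\

Throughout, $n\ge2$, the letter $C$ denotes absolute constants, and $a\lesssim b$ means $a\le Cb$.

\begin{theo}\label{main}
Every $n$-point metric space $X$ satisfies
\[
c_2(X)\le 2400\,M_2(X)\sqrt{\log_2 n}.
\]
\end{theo}

\begin{theo}\label{banach}
Let $1<p<2$. Every $n$-point subset $X$ of a $p$-smooth Banach space with constant $K$ satisfies
\[
c_2(X)\le\frac{CK}{2-p}\,(\log n)^{1/p}.
\]
\end{theo}

\begin{theo}\label{counter}
For every $\eta\in(0,1)$ there are finite metric spaces $Y_m$ with $|Y_m|\to\infty$ such that $\sup_m M_p(Y_m)<\infty$ for every $p\in(1,2)$, while
\[
c_2(Y_m)\ge(\log|Y_m|)^{1-\eta}.
\]
\end{theo}

\Rk Theorem \ref{main} is sharp. Let $d$ be the path metric of an $n$-vertex expander of bounded degree, and let $\frac12\le a\le1$. Then $d^a$ has distortion $\gtrsim(\log n)^a$. Since $d\le d^{2a}\lesssim(\log n)^{2a-1}d$, the triangle inequality for $d$ shows that $d^a$ has $M_2\lesssim(\log n)^{a-1/2}$.
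\\

So {\it the question has a positive answer for $p=2$ and a negative answer for every $p\in(1,2)$}. The earlier improvements of Bourgain's bound known to us rest on two kinds of extra structure. The first is a supply of random partitions. This gives $O(\sqrt{\log n})$ for planar graphs (Rao \cite{rao}) and for doubling spaces (see Krauthgamer, Lee, Mendel and Naor \cite{klmn}). Both classes have Markov type 2, by Ding, Lee and Peres \cite{dlp}. The second is a given map into Hilbert space with good continuity properties. For subsets of $L_1$, which lie outside our theorems, this led to the bound of Arora, Lee and Naor \cite{aln} and then to the sharp $O(\sqrt{\log n})$ of Chang, Naor and Ren \cite{cnr}. For $L_p$ with $p>2$ the Mazur map has been used, by Krauthgamer, Petruschka and Sapir \cite{kps} and by Naor and Ren \cite{nr}. The latter paper, which is the closest to ours, obtains $p^3(\log n)^{1/2+o(1)}$. For Alexandrov spaces of unrestricted dimension, and for general superreflexive spaces, we know of no earlier bound below $\log n$.

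We record two applications.

\begin{theo}\label{appl}
An $n$-point set has Euclidean distortion\\
a) $O(\sqrt{p\log n})$ if it lies in $L_p$ or in the Schatten class $S_p$, $2\le p<\infty$;\\
b) $O(\sqrt{\log n})$ if it lies in an Alexandrov space of nonnegative curvature, and this order is attained in the Wasserstein space ${\cal P}_2(\R^3)$;\\
c) $O_E((\log n)^{1-\eta})$, for some $\eta=\eta(E)>0$, if it lies in a superreflexive Banach space $E$.
\end{theo}

The upper bounds come from Theorems \ref{main} and \ref{banach}, Remark 2 and Proposition \ref{known}. For the lower bound in b), the square root of every finite metric embeds almost isometrically into ${\cal P}_2(\R^3)$ \cite{ann}, and we apply this to expanders. We do not claim that a) is sharp for fixed $p$.

\begin{theo}[Lipschitz extension]\label{ext}
Let $A$ be a closed subset of a metric space $X$, with doubling constant at most $\lambda$, where $\lambda\ge2$. Every $1$-Lipschitz map from $A$ into a Banach space extends to $X$ with Lipschitz constant at most $CM_2(X)\sqrt{\log\lambda}$.
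\end{theo}

For $n$ points in $L_p$, $p>2$, this gives $O(\sqrt{p\log n})$, against $O(p^2\sqrt{\log n})$ in \cite{nr}. For Hilbert space the bound $O(\sqrt{\log n})$ is due to Lee and Naor \cite{ln}.

The proof of Theorem \ref{main} adapts the embedding method of Petersen, Wei and Ye \cite{pwy}. They smooth a Riemannian metric by mapping local patches into $L^2$ and pulling back. Abresch \cite{a} had done this with distance functions. Their idea was to use solutions of a differential equation instead, and to average these solutions to gain the control that a single one lacks. Bourgain's embedding is also built from distance functions, and we replace them by solutions of a heat equation.

A metric space has no preferred Laplacian. We therefore use all reversible ones and let the minimax theorem do the averaging, a use of duality in the spirit of \cite{ba,llr}. Markov type keeps the solutions localized, and entropy bounds the energy of their square roots. Heat kernel embeddings go back to B\'erard, Besson and Gallot \cite{bbg}. The link between entropy and square roots of kernels is familiar for random walks \cite{ek,bdky} and for the Fisher metric \cite{ck}. The local embeddings are glued according to the growth of balls, an idea taken from \cite{klmn}.

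The same scheme proves Theorem \ref{banach}, once the speed of walks on $n$ points is estimated. For this we combine the forward and backward martingales of \cite{npss} with a chaining argument of the kind used in online learning \cite{rst,bdr}. The resulting exponent $\frac1p-\frac12$ is the one in the extension theorem of Marcus and Pisier \cite{mp}. For Theorem \ref{counter} we start from a quotient of a torus by a code, following Khot and Naor \cite{kn}. We then give it a fine structure on which diffusion is faster than the large scale distances suggest. The gain is spread over so many scales that Markov type $p<2$ does not detect it.

\section{Markov Type, Weak Markov Type and Gluing}

Let $Y\subset X$ be finite, let $\pi$ be a positive probability vector on $Y$, and let $\beta_{xy}=\beta_{yx}\ge0$. These data define a Laplacian and an energy,
\begin{equation}\label{lap}
\Delta\varphi(x)=\frac1{\pi_x}\sum_y\beta_{xy}(\varphi(y)-\varphi(x)),\qquad
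{\cal E}=\sum_{x,y}\beta_{xy}\,d(x,y)^2 .
\end{equation}
Let $Z_s$ be the continuous time chain with generator $\Delta$ and initial law $\pi$. The {\it weak Markov type constant} $W(X)$ is the infimum of the $W\ge1$ such that
\begin{equation}\label{weak}
\E\,d(Z_0,Z_s)\le W\sqrt{s\,{\cal E}}
\end{equation}
for all such data and all $s>0$. For large $T$, the matrix $I+\frac sT\Delta$ defines a reversible chain with mean square step $s{\cal E}/T$, and its $T$-th power tends to $e^{s\Delta}$. Hence
\begin{equation}\label{wm}
W(X)\le M_2(X).
\end{equation}

We shall use the following known estimates.

\begin{prop}\label{known}
a) Hilbert space has $M_2=1$.\\
b) A $2$-smooth space with constant $K$ has $M_2\le CK$.\\
c) For $2\le p<\infty$, the spaces $L_p$ and $S_p$ are $2$-smooth with $K=\sqrt{p-1}$.\\
d) An Alexandrov space of nonnegative curvature has $M_2\le1+\sqrt2$.\\
e) ${\cal P}_2(\R^3)$ is an Alexandrov space of nonnegative curvature.
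\end{prop}

These are found in \cite{ba}, \cite{npss}, \cite{bcl}, \cite{oh} and \cite{st} respectively.

All balls $B(x,r)$ are closed. The next two sections produce the following local embedding.

\begin{prop}\label{local}
Let $r>0$, $\lambda\ge2$, and let ${\cal N}\subset X$ have at most $\lambda$ points in each ball of radius $4r$. If $W=W(X)<\infty$, there is a map $F=(F_z):X\to\ell_2({\cal N})$ such that\\
1) $\|F\|\le1$, and $F_z(x)=0$ whenever $d(x,z)\ge4r$;\\
2) $\|F(x)\|\ge\frac12$ whenever $d(x,{\cal N})\le r$;\\
3) $F$ has Lipschitz constant at most $8W\sqrt{\log\lambda}/r$.
\end{prop}

Assuming this for now, we pass from local embeddings to a global one.

\begin{prop}\label{glue}
If $X$ has $n$ points, then $c_2(X)\le2400\,W(X)\sqrt{\log_2n}$.
\end{prop}
\Pf For $k\in\Z$ and $r=2^k$ put
\[
\rho_k(x)=\log_2\frac{|B(x,17r)|}{|B(x,r/2)|},\qquad
\tilde\rho_k(x)=\log_2\frac{|B(x,32r)|}{|B(x,r/4)|}.
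\]
By telescoping, $\sum_k\tilde\rho_k(x)\le7\log_2n$. For $l=0,1,\dots$ let
\[
S_{kl}=\{x:\ 2^l\le\rho_k(x)<2^{l+1}\}.
\]
Only finitely many of these sets are nonempty, and we consider only those.

Let ${\cal N}$ be a maximal subset of $S_{kl}$ with mutual distances greater than $r$, and let $\lambda=2^{2^{l+1}}$. For any $x\in X$, the balls $B(z,r/2)$ with $z\in{\cal N}\cap B(x,4r)$ are disjoint subsets of $B(x,5r)$. Each has at least $|B(z,17r)|/\lambda\ge|B(x,5r)|/\lambda$ points. So there are at most $\lambda$ of them, and Proposition \ref{local} gives a map $F$. Set
\[
G_{kl}(x)=r\,\Big(1-\frac4r\,d(x,S_{kl})\Big)_+F(x),\qquad G=\bigoplus_{k,l}G_{kl}.
\]
The Lipschitz constant of $G_{kl}$ is at most $8W\sqrt{2^{l+1}\log2}+4\le14\,W2^{l/2}$.

If $G_{kl}(x)\ne0$, then $x$ is within $r/4$ of some $x'\in S_{kl}$, and therefore $2^l\le\rho_k(x')\le\tilde\rho_k(x)$. Summing first over $l$ we get
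\begin{eqnarray*}
\|G(x)-G(y)\|^2&\le&196\,W^2d(x,y)^2\sum_k2\big(\tilde\rho_k(x)+\tilde\rho_k(y)\big)\\
&\le&75^2\,W^2\,d(x,y)^2\log_2n .
\end{eqnarray*}

For the lower bound let $x\ne y$, and choose $r=2^k$ with $8r\le d(x,y)<16r$. We may assume $|B(x,r/2)|\le|B(y,r/2)|$. These two balls are disjoint and lie in $B(x,17r)$. Thus $\rho_k(x)\ge1$, and $x\in S_{kl}$ for some $l$. By 2) we have $\|G_{kl}(x)\|\ge r/2$. By 1) the vectors $G_{kl}(x)$ and $G_{kl}(y)$ have disjoint supports. Hence $\|G(x)-G(y)\|\ge d(x,y)/32$.
\qed

\section{Embedding I}

Let $Y\subset X$ be finite, and let $\{V_i\}_{i\in I}$ be a partition of $Y$. The indicator functions of the cells map $Y$ into $\ell_2(I)$. This map is perfectly localized but has no useful Lipschitz bound. We smooth it by the heat equation and take square roots. A small constant $\theta$ is put under the root. Its effect is that the estimate involves $\log(1/\theta)$ rather than the logarithm of the total number of cells.

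Let ${\cal K}$ be the compact convex set of maps $u=(u_i)$ from $Y$ to probability vectors on $I$. For $u\in{\cal K}$ define
\[
a_x(u)=\sum_{i:\,V_i\cap B(x,r)=\emptyset}u_i(x),\qquad
h_{xy}(u)=\sum_i\Big(\sqrt{\theta+u_i(x)}-\sqrt{\theta+u_i(y)}\Big)^2 .
\]

\begin{prop}\label{heat}
Given $r,\theta>0$, put $\Lambda=8W^2r^{-2}\log(1+1/\theta)$. There is $u\in{\cal K}$ such that
\[
a_x(u)\le\tfrac14,\qquad h_{xy}(u)\le\Lambda\,d(x,y)^2\qquad\mbox{for all }x,y\in Y.
\]
\end{prop}
\Pf We may assume $|Y|\ge2$. The functions $a_x$ are linear. The functions $h_{xy}$ are convex, because $\sqrt{ab}$ is concave in $(a,b)$. By the minimax theorem it suffices to find, for each choice of nonnegative weights $\pi_x$ and $\beta_{xy}$, some $u\in{\cal K}$ with
\begin{equation}\label{dual}
\sum_x\pi_x\big(a_x(u)-\tfrac14\big)+\sum_{x,y}\beta_{xy}\big(h_{xy}(u)-\Lambda d(x,y)^2\big)\le0 .
\end{equation}
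By compactness we may take all weights positive. We may also take $\beta$ symmetric and $\sum\pi_x=1$. The weights then define $\Delta$ and ${\cal E}>0$ as in (\ref{lap}). Let $u^s\in{\cal K}$ solve
\[
\partial_su_i^s=\Delta u_i^s,\qquad u_i^0={\bf 1}_{V_i}.
\]
Thus $u_i^s(x)={\mathbb P}(Z_s\in V_i\mid Z_0=x)$. Put $t=r^2/(16W^2{\cal E})$. For all $s\le t$, (\ref{weak}) gives
\begin{equation}\label{loc}
\sum_x\pi_xa_x(u^s)\le{\mathbb P}\big(d(Z_0,Z_s)>r\big)\le\tfrac14 .
\end{equation}

Now let $\Phi(v)=\int_0^v\log(1+w/\theta)\,dw$ and $H(s)=\sum_{x,i}\pi_x\Phi(u_i^s(x))$. Then $H\ge0$ and $H(0)=\Phi(1)\le\log(1+1/\theta)$. Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ for $a,b>0$, summation by parts yields
\begin{eqnarray*}
-H'(s)&=&\frac12\sum_{x,y,i}\beta_{xy}\big(u_i^s(x)-u_i^s(y)\big)\log\frac{\theta+u_i^s(x)}{\theta+u_i^s(y)}\\
&\ge&2\sum_{x,y}\beta_{xy}h_{xy}(u^s).
\end{eqnarray*}
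Hence some $s\in[0,t]$ has
\[
\sum_{x,y}\beta_{xy}h_{xy}(u^s)\le\frac{\log(1+1/\theta)}{2t}=\Lambda{\cal E}.
\]
Together with (\ref{loc}) this proves (\ref{dual}).
\qed

\section{Embedding II}

We now cut off the functions of \S3 to obtain the local embedding, and we derive Theorems \ref{main} and \ref{ext} from it.
\\

{\em Proof of} Proposition \ref{local}. We look for $F$ in the compact space $[0,1]^{X\times{\cal N}}$. Condition 1) confines each $F(x)$ to a fixed finite set of coordinates, so 1)--3) are closed conditions. It is therefore enough to satisfy them on an arbitrary finite $Y\subset X$.

Assign each $y\in Y$ with $d(y,{\cal N})\le2r$ to a nearest point $z\in{\cal N}$. This defines cells $V_z$, and the remaining points form one more cell. Let $u$ be given by Proposition \ref{heat} with $\theta=1/(16\lambda)$, where $u_z=0$ if $V_z$ is empty. For $z\in{\cal N}$ put
\[
f_z=\sqrt{\theta+u_z}-\sqrt\theta,\qquad
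\chi_z=\min\Big\{1,\Big(4-\frac{d(\cdot,z)}r\Big)_+\Big\},\qquad F_z=\chi_zf_z .
\]
As $0\le f_z\le\sqrt{u_z}$, we have $\|f\|\le1$ and 1) holds.

Suppose $d(x,{\cal N})\le r$. Every cell meeting $B(x,r)$ is then a $V_z$ with $z$ in $J={\cal N}\cap B(x,3r)$. On $J$ we have $\chi_z(x)=1$. Since $\sqrt{u_z}\le f_z+\sqrt\theta$ and $|J|\le\lambda$,
\[
\|F(x)\|\ge\Big(\sum_{z\in J}u_z(x)\Big)^{1/2}-\sqrt{\lambda\theta}\ge\frac{\sqrt3}2-\frac14>\frac12 .
\]
Finally, each $\chi_z$ is $1/r$-Lipschitz, so
\[
\|F(x)-F(y)\|\le\sqrt{h_{xy}(u)}+\frac{d(x,y)}r
\le\Big(W\sqrt{8\log(1+16\lambda)}+1\Big)\frac{d(x,y)}r .
\]
For $\lambda\ge2$ and $W\ge1$ the bracket is at most $8W\sqrt{\log\lambda}$.
\qed\\

{\em Proof of} Theorem \ref{main}. Combine Proposition \ref{glue} with (\ref{wm}).
\qed\\

{\em Proof of} Theorem \ref{ext}. What remains is a Whitney argument, as in \cite{ln}. Let $f$ be the given map, $\delta=d(\cdot,A)$ and $\Theta=W(X)\sqrt{\log\lambda}$. For $r=2^k$ let ${\cal N}$ be a maximal subset of $A$ with mutual distances greater than $r/2$. Any ball of radius $4r$ in $X$ contains at most $\lambda^5$ of its points. With $F$ from Proposition \ref{local}, define on $\{\delta<r/2\}$
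\[
E_k(x)=\sum_z\frac{F_z(x)^2}{\|F(x)\|^2}\,f(z).
\]
The coefficients form a probability vector supported in $B(x,4r)$. By 2) and 3) this vector is a $C\Theta/r$-Lipschitz function of $x$ into $\ell_1$. Treating the cases $d(x,y)\le r$ and $d(x,y)>r$ separately, we see that $E_k$ is $C\Theta$-Lipschitz. Also
\begin{equation}\label{near}
\|E_k(x)-f(a)\|\le4r+d(x,a)\qquad\mbox{for }a\in A.
\end{equation}

Let $\psi_k$ be the piecewise linear partition of unity on $(0,\infty)$ with $\psi_k(2^{k-3})=1$ and support $[2^{k-4},2^{k-2}]$. Extend $f$ by $\tilde f=\sum_k\psi_k(\delta)E_k$ off $A$. By (\ref{near}), $\|\tilde f(x)-f(a)\|\le65\,d(x,a)$ for $a\in A$.

Now let $\delta(x)\ge\delta(y)$. If $d(x,y)\ge\delta(x)/2$, the last estimate gives $\|\tilde f(x)-\tilde f(y)\|\lesssim d(x,y)$. Otherwise only boundedly many $k$ contribute at $x$ or $y$. For these, $2^k$ is comparable to $\delta(x)$ and $E_k$ is defined at both points. Then $\tilde f(x)-\tilde f(y)$ equals
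\[
\sum_k\psi_k(\delta(x))\big(E_k(x)-E_k(y)\big)+\sum_k\big(\psi_k(\delta(x))-\psi_k(\delta(y))\big)\big(E_k(y)-\tilde f(y)\big),
\]
which has norm $\lesssim\Theta\,d(x,y)$.
\qed

\section{Proof of Theorem 1.2}

We fix a $p$-smooth space with constant $K$, where $1<p<2$. In view of Proposition \ref{glue}, our task is to show that an $n$-point subset $X$ satisfies
\begin{equation}\label{wp}
W(X)\lesssim\frac K{2-p}\,(\log n)^{\frac1p-\frac12}.
\end{equation}

\begin{lem}\label{mart}
Let $h\ge1$, and let ${\cal F}$ be a symmetric set of at most $e^h$ functionals of norm at most $1$. If $D_1,\dots,D_T$ are martingale differences on a finite probability space, then
\[
\E\max_{\varphi\in{\cal F}}\varphi\Big(\sum_tD_t\Big)\lesssim\frac K{2-p}\,h^{\frac1p-\frac12}\Big(\sum_t\E\|D_t\|^2\Big)^{1/2}.
\]
\end{lem}
\Pf We first symmetrize. At step $t$ draw two conditionally independent samples of the next state, and let $x_t$ be the difference of the two resulting increments. A fair sign $\epsilon_t$ decides which sample is kept. Then $\epsilon_tx_t$ is the kept increment minus the discarded one, and the discarded increments have mean zero given all the kept states. By Jensen's inequality and scaling, it suffices to treat $\sum\epsilon_tx_t$ under the assumption $\E\sum\|x_t\|^2\le1$. Here $x_t$ is {\it predictable}, that is, known before $\epsilon_t$ is drawn.

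Choose $J$ with $h\le2^J<2h$. By (\ref{smooth}), the sum of the terms with $\|x_t\|^2>2^{-J}$ has $p$-th moment at most $K^p2^{J(1-p/2)}$. This is within the required bound, so we may assume that $\|x_t\|^2\le2^{-J}$ always. Let $\varphi$ be the random functional at which the maximum is attained, and write $\hat x_t=x_t/\|x_t\|$, with $\hat 0=0$.

We use the following standard inequality. Let $(a_t^c)$ be a countable family of real predictable sequences, with weights $w(c)>0$ of sum at most $1$. Then for any random index $c$,
\begin{equation}\label{max}
\E\sum_t\epsilon_ta_t^c\le\Big(2\;\E\sum_t(a_t^c)^2\cdot\E\log\frac1{w(c)}\Big)^{1/2}.
\end{equation}
Indeed, $\exp(\gamma\sum\epsilon_ta_t^c-\frac{\gamma^2}2\sum(a_t^c)^2)$ has mean at most $1$ for each fixed $c$. One sums with the weights, applies Jensen's inequality and optimizes over $\gamma>0$.

Fix $\lambda=2^j$ with $0\le j\le J$. We shall approximate $\varphi(x_t)$ by a member of a small family of predictable sequences. Let $\omega_t$ be independent uniform variables on $(0,1)$, drawn in advance, and {\it mark} the time $t$ if $\omega_t\le\lambda\|x_t\|^2$. Let $\tau_1<\tau_2<\cdots$ be the marked times. Their expected number is at most $\lambda$. Put $\Psi=\|\cdot\|^p/p$. By (\ref{smooth}) and convexity, $\Psi$ is differentiable and
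\begin{equation}\label{psi}
\Psi(x+y)\le\Psi(x)+\Psi'(x)y+2K^p\|y\|^p .
\end{equation}
Set $\mu=(4K^p\lambda)^{-1/p}$ and $\nu=1/(\lambda\mu)\le4K\lambda^{1/p-1}$. To a finite string of integers $c=(c_1,\dots,c_q)$ associate
\[
g_t^c=\Psi'\Big(\mu\sum_{i\le q,\ \tau_i<t}c_i\hat x_{\tau_i}\Big),\qquad
w(c)=\frac12\prod_{i\le q}\frac{2^{-|c_i|}}6 .
\]
Each sequence $g_t^c(x_t)$ is predictable, and the weights add up to $1$.

We select a random string recursively, with one entry for each marked time. Writing $e_t=(\varphi-g_t^c)(\hat x_t)$, let $c_i$ be the integer determined by
\[
c_ie_{\tau_i}\ge0,\qquad\nu|c_i|^{p-1}\le|e_{\tau_i}|<\nu(1+|c_i|)^{p-1}.
\]
By (\ref{psi}), adding $\mu c_i\hat x_{\tau_i}$ to the argument changes the function $\Psi-\varphi$ by at most
\[
-\mu\nu|c_i|^p+2K^p\mu^p|c_i|^p=-\frac{|c_i|^p}{2\lambda}.
\]
This function starts at $0$ and is never below $\frac1p-1\ge-\frac12$. Therefore $\sum|c_i|^p\le\lambda$, and so $\E\log(1/w(c))\le4\lambda$.

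Since $2p-2\le p$, we also have $e_{\tau_i}^2\le2\nu^2(1+|c_i|^p)$. Neither $x_t$ nor $e_t$ depends on $\omega_t$. Consequently
\[
\E\sum_t\big((\varphi-g_t^c)(x_t)\big)^2=\frac1\lambda\,\E\sum_ie_{\tau_i}^2\le4\nu^2 .
\]

Denote the sequence just selected by $g^{(j)}_t$, and put $g^{(-1)}_t=0$ and $g^{(J+1)}_t=\varphi$. For $0\le j\le J+1$, apply (\ref{max}) to $(g_t^{(j)}-g_t^{(j-1)})(x_t)$. We use product weights, giving each element of ${\cal F}$ the weight $e^{-h}$. The two factors on the right of (\ref{max}) are $\lesssim K^22^{2j(1/p-1)}$ and $\lesssim2^j$. Hence
\[
\E\sum_t\epsilon_t\varphi(x_t)\lesssim K\sum_{j=0}^{J+1}2^{j(\frac1p-\frac12)}\lesssim\frac K{2-p}\,h^{\frac1p-\frac12}.
\]
\qed\\

To prove (\ref{wp}), let $Z_0,\dots,Z_T$ be the stationary chain with transition matrix $I+\frac sT\Delta$, and let $b(x)=\E(Z_1-Z_0\mid Z_0=x)=O(1/T)$. Put
\[
D_t=Z_t-Z_{t-1}-b(Z_{t-1}),\qquad D_t^*=Z_{t-1}-Z_t-b(Z_t).
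\]
The $D_t$ are martingale differences. By reversibility so are the $D_t^*$, read backwards. Each has mean square at most $4s{\cal E}/T$, and
\[
2(Z_T-Z_0)=\sum_tD_t-\sum_tD_t^*+b(Z_0)-b(Z_T).
\]
Apply Lemma \ref{mart} to both sums, with ${\cal F}$ a symmetric set of at most $n^2$ norming functionals for the differences of points of $X$. Letting $T\to\infty$ gives (\ref{wp}).
\qed

\section{Proof of Theorem 1.3}

A {\it circulation} on a finite oriented graph is a function $\theta$ on the edges such that $\sum_e\theta(e)(g(e^+)-g(e^-))=0$ for all functions $g$ on the vertices. Here $e^-$ and $e^+$ are the tail and head of $e$. Averages over edges are denoted by $\E$. Our building block is a graph with vector labels along which every path makes slow progress, although flows do not.

\begin{lem}\label{gadget}
There is an absolute $c\in(0,1)$ with the following property. For every large $N$ there are a finite oriented graph $G$ on which the constant $1$ is a circulation, labels $u(e)\in\{\pm1\}^N$, and a circulation $S$ with values in $\R^N$, such that\\
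1) $\E\,Su^{\top}=I$ and $\E\langle S,\xi\rangle^2\le4|\xi|^2$ for all $\xi\in\R^N$;\\
2) along any nonbacktracking path of $N$ edges, the sum of the labels, signed by the direction of travel, has Euclidean norm at most $N/(2c)$.
\end{lem}
\Pf By \cite{es} there is a $4$-regular graph of girth greater than $N$ with at most $C^N$ vertices. The girth forces its number of edges $q$ to be at least $3^{N/2-1}$. Give it an Eulerian orientation, and choose all coordinates of all labels to be independent fair signs.

A path as in 2) has distinct edges. A sum $Y$ of $N$ fair signs has $\E e^{Y^2/4N}\le\sqrt2$. So 2) fails for a given path with probability at most $2^{N/2}e^{-N/(16c^2)}$. There are at most $(4C)^N$ paths. Hence for small $c$, 2) holds with probability tending to $1$.

Let $\Pi$ be the orthogonal projection onto circulations. Its rank is at least $q/2$. The matrix $A_{ab}=q^{-1}\langle u_a,\Pi u_b\rangle$ has mean $q^{-1}(\operatorname{tr}\Pi)I$, and each entry has variance at most $2/q$. Thus $A\ge\frac14I$ with probability tending to $1$. Then $S=A^{-1}\Pi u$ satisfies 1), since $\E\,SS^\top=A^{-1}$.
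\qed\\

Fix $N$ with $L=c\sqrt N\ge2$. Let $m$ be large in terms of $N$, and put
\[
k=N^m,\quad R=k^2,\quad Q=2k^3,\quad B=L(N+1)(N+2),
\]
\[
\ell_j=R^{-j},\qquad\delta_j=L^{-j}\ell_j,\qquad b_j=B\delta_j\qquad(0\le j\le m).
\]
The symbol $\lesssim_N$ allows the constant to depend on $N$ but not on $m$.
\\

\noindent{\bf The graphs}. We define oriented metric graphs $X_0,\dots,X_m$, the edges of $X_j$ having length $\ell_j$. The position along an edge gives a {\it phase} $\sigma:X_j\to\R/\ell_j\Z$. Let $X_0$ be the cycle $\R/Q\Z$. For $j\ge1$ let $G_j$ be the cover of $G$ with vertex set $V(G)\times(\Z/R)^N$, with edges from $(e^-,z)$ to $(e^+,z+u(e))$, and with edge length $\ell_j$. Let $\tau:G_j\to(\R/\ell_{j-1}\Z)^N$ send $(v,z)$ to $\ell_jz$ and have velocity $u(e)$ along edges. Set
\[
X_j=\{(\gamma,x_1,\dots,x_N)\in G_j\times X_{j-1}^N:\ \sigma(x_a)=\tau_a(\gamma)\mbox{ for all }a\}.
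\]
Its vertices are the points for which $\gamma$ is a vertex. Its edges are the tuples of edges $(e;e_1,\dots,e_N)$, oriented like $e$. Along such an edge, $x_a$ moves inside $e_a$ with velocity $u_a(e)=\pm1$. If $q_j$ is the number of edges of $X_j$, then $q_j=qR^Nq_{j-1}^N$, so
\begin{equation}\label{size}
\log q_m\lesssim_Nk\log k .
\end{equation}

Iterating the projections gives a map $\pos:X_j\to(\R/Q\Z)^{N^j}$. It has velocity $U\in\{\pm1\}^{N^j}$ on each edge, where $U=1$ on $X_0$ and $U=(u_a(e)U(e_a))_a$ in general. Similarly define $T=1$ on $X_0$ and $T=(S_a(e)T(e_a))_a$ in general. The group $(\Z/Q)^{N^j}$ acts on $X_j$ through the $x_a$. This action preserves $\sigma$, $U$ and $T$, and it translates $\pos$. By induction there is a vertex $o$ with $\pos(o)=0$.

If $\theta$ is a circulation on $G_j$ and $\theta_1,\dots,\theta_N$ are circulations on $X_{j-1}$, then $\theta(e)\prod\theta_a(e_a)$ is a circulation on $X_j$. To see this, given $g$, put
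\[
\bar g(\gamma)=\sum_{e_1,\dots,e_N}g(\gamma,x_1,\dots,x_N)\prod_a\theta_a(e_a),
\]
where $x_a$ is the point of $e_a$ with phase $\tau_a(\gamma)$. When this phase is $0$, heads and tails give the same sum, because $\theta_a$ is a circulation. The sum to be checked is therefore $\sum_e\theta(e)(\bar g(e^+)-\bar g(e^-))=0$.

It follows by induction that $1$ and $T$ are circulations on each $X_j$. The entries of a random tuple $(e;e_1,\dots,e_N)$ are independent, so Lemma \ref{gadget} gives on $X_m$
\begin{equation}\label{flow}
\E\,TU^\top=I,\qquad\E\langle T,\xi\rangle^2\le4^m|\xi|^2 .
\end{equation}

\noindent{\bf The metrics}. Let $\rho_j$ be $L^{-j}$ times the path metric of $X_j$, infinite between components. Put $d_0=\rho_0$. Given $d_{j-1}$, define on $X_j$
\[
D(x,y)=\Big(\frac1N\sum_ad_{j-1}(x_a,y_a)^2\Big)^{1/2},
\]
and let $d_j$ be the largest pseudometric with $d_j\le\rho_j$ and $d_j\le D+b_j$. It is invariant under the group.

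\begin{lem}\label{metric}
For $j\ge1$,
\[
|d_j-D|\le b_j,\qquad D\le Ld_j,\qquad
\min\{\rho_j,\delta_j\}\le d_j\le D+B\min\{\rho_j,\delta_j\}.
\]
Moreover $d_j=\rho_j$ whenever $d_j<b_j$.
\end{lem}
\Pf We first show that $D\le\rho_j+b_j$. Consider a path of length $s$ in $G_j$. Remove its backtracking and cut it into blocks of $N$ edges. By Lemma \ref{gadget}, the increment of a continuous lift of $\tau$ has quadratic mean at most $s/(2L)+(N+2)\ell_j$.

Next take a path in $X_j$ of length $s\le\ell_{j-1}/2$. For each $a$ such that $x_a$ meets a vertex of $X_{j-1}$, cut the path at one time when it does. Throughout the path, the distance from $x_a$ to that vertex equals the absolute difference of the lifted phases. Thus for every $a$, the displacement of $x_a$ is at most the sum of the absolute increments of its lifted phase over the resulting pieces. There are at most $N+1$ pieces. By Minkowski's inequality the endpoints satisfy
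\[
D\le L^{1-j}\Big(\frac s{2L}+(N+1)(N+2)\ell_j\Big)=\tfrac12L^{-j}s+b_j .
\]
When $s=\ell_{j-1}/2$ this is at most $L^{-j}s$, because $R\ge4B$. Cutting an arbitrary path into such pieces and a remainder gives $D\le\rho_j+b_j$.

The distance $d_j$ is the infimum of the costs of chains made of paths, at cost $\rho_j$, and jumps, at cost $D+b_j$. A chain with $i$ jumps has at most $i+1$ paths, so it costs at least $D-b_j$. A chain of cost less than $b_j$ has no jump, which gives the last assertion. If $d_j=\rho_j$ then $D\le Ld_j$ directly, and otherwise $D\le d_j+b_j\le2d_j$. The remaining inequalities follow from the last assertion and the definition.
\qed\\

Write $d=d_m$. For $0\le j\le m$ let $D_j$ be the quadratic mean of $d_j$ over the $N^{m-j}$ projections $X_m\to X_j$. For $j>m$ put $D_j=d$ and $\delta_j=b_j=0$. Lemma \ref{metric} gives
\begin{equation}\label{levels}
|d-D_j|\le2b_{j+1},\qquad D_j\le LD_{j+1}.
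\end{equation}
In particular $|d-D_0|\le1$, where $D_0$ is $k^{-1/2}$ times the flat distance between positions.

By the Gilbert--Varshamov bound there is a linear code ${\cal C}\subset{\mathbb F}_2^k$ of dimension at most $k/2$ whose dual has no nonzero word of weight less than $k/20$. It acts on $X_m$ through the translations $\frac Q2v$, $v\in{\cal C}$. We let $Y_m$ be the quotient of the vertex set of $(X_m,d)$ by ${\cal C}$.

\begin{prop}\label{type}
For each $p\in(1,2)$, the constant $M_p(Y_m)$ is bounded independently of $m$.
\end{prop}
\Pf For $j\ge1$ the metric $\min\{\rho_j,\delta_j\}$ is equivalent, with absolute constants, to a Hilbertian metric $h_j$. To obtain it, trisect the edges, send the vertices to orthogonal vectors of length $\delta_j$, and extend linearly. Let $h_0$ be the chordal metric of the cycle. Let $H_j$ be the quadratic mean of $h_j$ over the projections, with $H_j=0$ for $j>m$. These are Hilbertian, and Lemma \ref{metric} gives
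\begin{equation}\label{hd}
H_j\lesssim D_j,\qquad D_{j+1}\le D_j+CB\,H_{j+1}.
\end{equation}

Given $r>0$, let $j$ be the largest index such that $j=0$ or $\delta_j\ge kr$. Then $b_{j+2}\le Bkr/R\le r/4$. Put $K_r=(H_j^2+H_{j+1}^2)^{1/2}$ and $\gamma=\log L/\log R$. We claim that
\begin{equation}\label{thr}
r\lesssim_NK_r\ \mbox{ if }r\le d<2r,\qquad
K_r\lesssim_Nr\,(d/r)^{1-\gamma}\ \mbox{ if }d\le r .
\end{equation}

In the first case (\ref{levels}) gives $D_{j+1}\ge r/2$ and $D_j\le3Lr$. If $j\ge1$, every projection to $X_j$ then has $d_j\le3L\sqrt k\,r<\delta_j$, hence $d_j=\rho_j\lesssim h_j$. So $D_j\lesssim H_j$, which also holds for $j=0$. Now apply (\ref{hd}).

In the second case assume $d>0$, and let $i\ge0$ be least with $b_{j+2+i}\le d$. By (\ref{levels}) and (\ref{hd}), $K_r\lesssim_ND_{j+1}\le3L^id$. If $i\ge1$, then $d<b_{j+1+i}\le R^{1-i}r$, so $L^{i-1}\le(r/d)^\gamma$. This proves (\ref{thr}).

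Consider a stationary reversible chain mapped into $X_m$, and let $d^{(t)}$ be its displacement after $t$ steps. The pseudometric $(1-e^{-K_r^2/r^2})^{1/2}$ is Hilbertian, because the Gaussian kernel is positive definite. Proposition \ref{known} a) and (\ref{thr}) give
\[
{\mathbb P}\big(r\le d^{(t)}<2r\big)\lesssim_Nt\;\E\min\big\{1,(d^{(1)}/r)^{2-2\gamma}\big\}.
\]
For large $m$ we have $2-2\gamma\ge(p+2)/2$. Multiplying by $r^p$ and summing over $r\in2^\Z$ bounds $M_p(X_m)$ in terms of $N$ and $p$.

It remains to pass to the quotient. Given a chain on $\Omega$ and $f:\Omega\to Y_m$, choose a lift $\tilde f$. Choose $v(\omega,\omega')=v(\omega',\omega)\in{\cal C}$ such that $\tilde f(\omega)$ and $\tilde f(\omega')+\frac Q2v(\omega,\omega')$ realize the quotient distance. The chain $(\omega,v)\to(\omega',v+v(\omega,\omega'))$ on $\Omega\times{\cal C}$ is reversible. Map it into $X_m$ by $\tilde f(\omega)+\frac Q2v$. It has the same step lengths as the given chain, and displacements at least as large. Thus $M_p(Y_m)\le M_p(X_m)$. The finitely many remaining $Y_m$ are finite spaces, so their constants are finite too.
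\qed

\begin{prop}\label{dist}
$c_2(Y_m)\gtrsim\sqrt k\,(L/2)^m$.
\end{prop}
\Pf Let $f$ be a $1$-Lipschitz map of $Y_m$ into a complex Hilbert space which contracts distances by a factor of at most ${\cal D}$. Lift it to the vertices of $X_m$. Expand it along the group:
\[
f(x+z)=\sum_\xi f_\xi(x)e^{i\alpha\cdot z},\qquad\xi\in\Z^k\cap[-\tfrac Q2,\t Q2)^k,\quad\alpha=2\pi\xi/Q .
\]
Call $\xi$ {\it odd} if $\xi\not\equiv0\pmod2$. Since $f$ is invariant under ${\cal C}$, $f_\xi$ vanishes unless $\xi$ mod $2$ lies in the dual code. So the odd $\xi$ that occur have $|\alpha|\gtrsim\sqrt k/Q$.

At least half of all $v\in{\mathbb F}_2^k$ are at Hamming distance at least $k/10$ from ${\cal C}$. For these, $o+z$ and $o+z+\frac Q2v$ are at distance $\gtrsim Q$ in $Y_m$. Averaging over $v$ and $z$, Parseval's identity gives
\begin{equation}\label{odd}
Q^2/{\cal D}^2\lesssim\sum_{\xi\ {\rm odd}}\|f_\xi(o)\|^2 .
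\end{equation}

Choose an edge $(x,x')$ uniformly among those with $\pos(x)\in[0,1)^k$. These edges form a fundamental domain for the group. Put
\[
A_\xi^2=\E\|f_\xi(x')-f_\xi(x)\|^2,\qquad B_\xi^2=\E\|f_\xi(x)-f_\xi(o)\|^2 .
\]
By Parseval, $\sum A_\xi^2\le\delta_m^2$ and $\sum B_\xi^2\le4$. For $\xi\ne0$ the function $g=f_\xi\,e^{-i\alpha\cdot\pos}$ is invariant under the group, and
\[
e^{-i\alpha\cdot\pos(x')}\big(f_\xi(x')-f_\xi(x)\big)=\big(g(x')-g(x)\big)+g(x)\big(1-e^{-i\ell_m\alpha\cdot U}\big).
\]
Multiply by $\langle T,\alpha\rangle/|\alpha|$ and average. The first term on the right drops out, because $T$ is an invariant circulation. The second differs from $i\ell_m(\alpha\cdot U)f_\xi(o)$ by at most
\[
\ell_m\sqrt k\,|\alpha|\Big(\|f_\xi(x)-f_\xi(o)\|+2\sqrt k\,|\alpha|\,\|f_\xi(o)\|\Big).
\]
Hence (\ref{flow}) and the Cauchy--Schwarz inequality yield
\[
\|f_\xi(o)\|\le\frac{2^mA_\xi}{\ell_m|\alpha|}+2^m\sqrt k\,B_\xi+2^{m+1}k|\alpha|\,\|f_\xi(o)\| .
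\]
If $|\alpha|\le\alpha_0=1/(2^{m+2}k)$, the last term can be absorbed. These $\xi$ therefore contribute $\lesssim4^m(Q^2L^{-2m}/k+k)$ to (\ref{odd}).

For the remaining $\xi$, note that each of the $k$ unit translations moves points by at most $2$. By Parseval again, $\sum_\xi|\alpha|^2\|f_\xi(o)\|^2\lesssim k$. So they contribute $\lesssim k/\alpha_0^2\lesssim4^mk^3$. Since $L^{2m}\le k$ and $Q=2k^3$, we have $k^3\le Q^2L^{-2m}/k$. Altogether
\[
Q^2/{\cal D}^2\lesssim4^mQ^2L^{-2m}/k .
\]
\qed\\

{\em Proof of} Theorem \ref{counter}. Proposition \ref{dist} says that
\[
c_2(Y_m)\gtrsim k\,(c/2)^m=k^{1-\log(2/c)/\log N}.
\]
Choose $N$ so that this exponent exceeds $1-\eta/2$. Then $|Y_m|\to\infty$, and by (\ref{size}) we have $c_2(Y_m)\ge(\log|Y_m|)^{1-\eta}$ for all large $m$. Proposition \ref{type} completes the proof.
\qed

\end{document}
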